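\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\mc}{\mathscr}
\newcommand{\mf}{\mathfrak}
\newcommand{\bN}{\mathbf N}
\newcommand{\bx}{\mathbf x}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\epsilon}
\newcommand{\ab}{\mathrm{ab}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Quartic polynomials represented by norm forms}
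\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse principle for the equation $f(t)=\bN_{K/\Q}(\bx)\neq0$ for every quartic polynomial $f$ and every number field $K$ with Galois group $S_n$ or $A_n$, once $n$ exceeds an absolute constant. For fields such as $\Q(2^{1/q})$, with $q$ a large prime, we allow $f$ to have many irreducible quartic factors. The sieve arguments of Irving and Shute stop at cubic factors, because the level of distribution of a binary quartic form is only the square root of the size of its values. We get past this point with a power-saving estimate for divisors of that critical size. We also obtain cases of the Harpaz--Wittenberg conjecture for closed points of degree four.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a number field $K$ of degree $n$, and write $\bN(\bx)$ for its norm form with respect to some basis over $\Q$. Given a nonzero polynomial $f\in\Z[t]$, we ask whether
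\begin{equation}\label{main}
f(t)=\bN(\bx)\neq0
\end{equation}
satisfies the \emph{Hasse principle}, that is, whether solubility over $\R$ and every $\Q_p$ implies solubility over $\Q$. A conjecture of Colliot-Th\'el\`ene \cite{CT} predicts that the Brauer--Manin obstruction is responsible for every failure.

If the Hasse principle holds for all constant $f$, then $K$ is said to satisfy the \emph{Hasse norm principle}. This is so when $n$ is prime \cite{Bartels}, and when the Galois closure of $K$ has group $S_n$ \cite{KV} or $A_n$ with $n\geq5$ \cite{Macedo}.

For arbitrary $K$, the conjecture has been proved for products of linear polynomials by Browning and Matthiesen \cite{BM}. For irreducible quadratics it is due to Derenthal, Smeets and Wei \cite{DSW}, building on Browning and Heath-Brown \cite{BHB}. Colliot-Th\'el\`ene and Salberger \cite{CTS} treat cubic $f$ when $n=3$. Quartic $f$ with $n=2$ give Ch\^atelet surfaces, which were dealt with by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD}. There are also results on average over $f$, such as \cite{SS}. We know of no field of degree $n>2$ for which all irreducible quartics have previously been treated.

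Sieve methods were brought to this problem by Irving \cite{Irving}, who handled an irreducible cubic $f$ and fields such as $\Q(2^{1/q})$. The work closest to ours is Shute's generalisation \cite{Shute}. Let $G$ be the Galois group of the Galois closure of $K$, acting on the $n$ embeddings of $K$. Let $\mc C\subset G$ consist of the elements whose cycle lengths have a common factor greater than $1$, and let $\mc C^{\ab}$ be its image in the abelianisation $G^{\ab}$. Put
\[
T(G)=\frac{\#\mc C}{\#G},\qquad T^{\ab}(G)=\frac{\#\mc C^{\ab}}{\#G^{\ab}}.
\]
Assuming the Hasse norm principle, Shute proves the Hasse principle for \eqref{main} when the irreducible factors of $f$ have degree at most $2$ and $T(G)$ is small. He allows cubic factors under a congruence hypothesis which makes $T^{\ab}(G)$ small. He also explains \cite[Remark 4.5]{Shute} why the method cannot accommodate a quartic factor, however small these densities are.

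We remove this restriction. Throughout the paper, $c$ is a sufficiently small positive absolute constant and $d\geq2$ is an integer.

\begin{theorem}\label{HP1}
Let $K$ satisfy the Hasse norm principle, and let $f\in\Z[t]$ have degree at most $d$. Suppose that the irreducible factors of $f$ have degree at most $4$, and that at most one of them has degree greater than $2$. If $T(G)\leq c/(d\log d)$, then \eqref{main} satisfies the Hasse principle.
\end{theorem}

The hypothesis on $K$ does not involve the coefficients of $f$. We therefore obtain fields for which all quartics are covered.

\begin{corollary}\label{Sn}
There is an absolute constant $n_0$ with the following property. If $n\geq n_0$ and $G$ is $S_n$ or $A_n$, then \eqref{main} satisfies the Hasse principle and weak approximation for every quartic polynomial $f$.
\end{corollary}

Our second result places no limit on the number of cubic and quartic factors.

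\begin{theorem}\label{HP2}
Let $K$ satisfy the Hasse norm principle. Let $f\in\Z[t]$ have degree at most $d$, and suppose that its irreducible factors have degree at most $4$. If $T^{\ab}(G)\leq c/d^3$, then \eqref{main} satisfies the Hasse principle.
\end{theorem}

For example, let $K=\Q(r^{1/q})$ have prime degree $q\geq3$. Then $G$ is the affine group of $\F_q$ and $\mc C$ consists of translations, so $T^{\ab}(G)=1/(q-1)$. The theorem applies as soon as $q$ is large in terms of $d$.

\medskip

The same methods apply to the conjecture of Harpaz and Wittenberg \cite[Conjecture 9.1]{HW} on locally split values of polynomials, which is recalled as Conjecture \ref{conj} below. Its data include irreducible polynomials $P_i$ and finite extensions $L_i$ of the fields $k_i=\Q[t]/(P_i)$. For arbitrary $L_i$, it is known when the $P_i$ are linear, by work of Matthiesen \cite{Matthiesen}, and for one linear and one quadratic polynomial, by work of Browning and Schindler \cite{BS}. Further cases are in \cite{HW,HWW,Shute}, and a recent related application of prime values of linear forms and a quadratic form is in \cite{AW}. We can now admit polynomials of degree $4$.

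\begin{theorem}\label{HWthm}
Let $P_1,\dots,P_r\in\Q[t]$ be distinct monic irreducible polynomials, each of degree at most $4$, with total degree at most $d$. Let $T_i$ be the proportion of fixed point free elements in the Galois group of the Galois closure of $L_i/k_i$. Then Conjecture \ref{conj} holds in either of the following cases.
\begin{enumerate}
\item At most one $P_i$ has degree greater than $2$, and $\sum_iT_i\leq c/(d\log d)$.
\item There is a set of at most $c\varphi(q)/d^3$ reduced classes modulo some integer $q$ such that, for all large primes $p$ outside these classes and all $i$, every place of $k_i$ above $p$ has a place of $L_i$ of degree $1$ above it.
\end{enumerate}
\end{theorem}

This has the following consequence for fibrations.

\begin{theorem}\label{fib}
Let $Z$ be a smooth, proper, geometrically irreducible variety over $\Q$, with a dominant morphism $Z\to\PP^1$ whose geometric generic fibre is rationally connected. Choose the coordinate on $\PP^1$ so that the fibre at infinity is smooth. Suppose that the non-split fibres lie over the points $P_i=0$ and are split by extensions $L_i/k_i$ as in Theorem \ref{HWthm}. If the smooth fibres over rational points satisfy the Hasse principle and weak approximation, then $Z(\Q)$ is dense in the Brauer--Manin set of $Z$.
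\end{theorem}

We briefly describe the proof. Let $F$ be an irreducible binary quartic form and let $a,b$ have size $X$. Counting lattice points, as in Daniel \cite{Daniel}, detects the divisors of $F(a,b)$ up to $X^{2-\eps}$. Switching to the complementary divisor detects those above $X^{2+\eps}$. Neither argument excludes the possibility that almost every value has an unwanted prime factor of size $X^{2+o(1)}$.

The new ingredient is Proposition \ref{balance}. It says that, on average, the number of ideal divisors of a given size does not change as that size moves through $X^2$, even under congruence conditions to a modulus which is a small power of $X$. Taking the difference of the counts at two sizes gives an exponential sum with no major arcs, which obeys a uniform square-root bound like that of Wilton \cite{Wilton} for cusp forms. We can therefore use a two-dimensional form of Jutila's circle method \cite{Jutila}, with moduli of our choosing. For moduli with many prime factors, the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and Graham and Ringrose \cite{GR}, saves a power of $X$. It follows that prime factors near $X^2$ are rare. Chebyshev's method then produces many values whose prime factors are all below $X^{2-\eps}$.

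We do not settle Colliot-Th\'el\`ene's conjecture for quartics and arbitrary $K$, and our method says nothing about irreducible factors of degree $5$ or more. The constant $c$ is effective but very small, so \cite{Shute} gives better numerical conditions in the cases that it covers.

\section{Main sieve results for binary forms}

Let $F\in\Z[x,y]$ be a primitive non-constant binary form of degree at most $d$, with no repeated factor, whose irreducible factors have degree at most $4$. Let $\mc B\subset\R^2$ be a non-empty bounded open set, let $\Delta\geq1$, and let $a_0,b_0\in\Z$. Let $\mc P$ be a set of primes which exceed $d$ and do not divide $\Delta$. We study
\[
S(\mc P,\mc B,X)=\#\left\{(a,b)\in X\mc B\cap\Z^2:
\begin{array}{l}(a,b)\equiv(a_0,b_0)\bmod\Delta,\\ p\nmid F(a,b)\text{ for all }p\in\mc P\end{array}\right\}.
\]

\begin{theorem}\label{sieve1}
Suppose that at most one irreducible factor of $F$ has degree greater than $2$, and that $\mc P$ has upper natural density at most $c/(d\log d)$ in the primes. Then $S(\mc P,\mc B,X)>0$ for all large $X$.
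\end{theorem}

\begin{theorem}\label{sieve2}
Suppose that, for some $q$, the set $\mc P$ is contained in a union of at most $c\varphi(q)/d^3$ reduced classes modulo $q$. Then $S(\mc P,\mc B,X)>0$ for all large $X$.
\end{theorem}

The proof also gives a result on friable values. Balog, Blomer, Dartyge and Tenenbaum \cite{BBDT} obtain the following statement with any exponent greater than $2$.

\begin{theorem}\label{friable}
There is an absolute constant $\eps>0$ such that, for every irreducible binary quartic form $F$ and all large $X$, there are $\gg_F X^2$ pairs $(a,b)\in[1,X]^2$ for which $F(a,b)$ has no prime factor exceeding $X^{2-\eps}$.
\end{theorem}

\section{Levels of distribution}

\subsection{Preliminaries}\label{prelim}
Let $\tau$ be $c/(d\log d)$ in the setting of Theorem \ref{sieve1}, and $c/d^3$ in that of Theorem \ref{sieve2}. In the first case put $q=1$. After a unimodular substitution we may assume that $F(1,0)\neq0$. Write $F=\pm F_1\cdots F_r$, with $F_i$ primitive and irreducible of degree $d_i$, and put
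\[
c_i=F_i(1,0),\qquad d_i^*=\min(d_i,2).
\]
There is an algebraic integer $\theta_i$ of degree $d_i$ such that $v_i=c_ia+\theta_ib$ has norm $c_i^{d_i-1}F_i(a,b)$.

Choose $P_0$ large in terms of $d$, and larger than every prime dividing $q\prod_ic_i\operatorname{disc}(\theta_i)$. We also require that $\#(\mc P\cap[1,x])\leq2\tau x/\log x$ for $x\geq P_0$. For each $p\in\mc P$ with $p\leq P_0$, restrict $(a,b)$ to a class modulo $p$ on which $p\nmid F(a,b)$, and remove $p$ from $\mc P$. Such a class exists because $p>d$. By refining the congruence condition further, we may assume that:
\begin{itemize}
\item every prime $p\leq P_0$ divides $\Delta$, and no prime of $\mc P$ does;
\item the part $n_i$ of $F_i(a,b)$ composed of primes dividing $\Delta$ is constant on our class, and so is $F_i(a,b)/n_i$ modulo $q$.
\end{itemize}

Let $\Phi\geq0$ be a nonzero, smooth, radially decreasing function supported on a closed disc in $\mc B$ where $F$ does not vanish. For $\mc E\subset\Z^2$, define
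\[
\bM(\mc E)=\sum_{\substack{(a,b)\in\mc E\\ (a,b)\equiv(a_0,b_0)\bmod\Delta}}\Phi\Big(\frac aX,\frac bX\Big),
\qquad \mc X=\frac{X^2}{\Delta^2}\int\Phi .
\]
If $\mc E$ is periodic, let $\varrho(\mc E)$ be its density in $\Z^2$. For $p\nmid\Delta$, let $\nu_i(p)$ be the number of prime ideals of norm $p$ in $\Q(\theta_i)$. Each such ideal $\mf p$ has $\varrho(\mf p\mid v_i)=1/p$. We put
\[
g(p)=\varrho(p\mid F)\leq\frac dp,\qquad g_i(p)=\varrho(p\mid F_i)=\frac{\nu_i(p)}p+O(p^{-2}).
\]
In the next two lemmas, $\mf a$ runs over the integral ideals of $\Q(\theta_i)$ coprime to $\Delta$. The first is a simple form of the estimates in \cite[Section 3]{Daniel} and \cite[Section 3]{Shute}.

\begin{lemma}\label{lod}
Let $1\leq R\leq X^2$ and $\gcd(m,\Delta)=1$. For each $\mf a$, let $\mc E_{\mf a}\subset\Z^2$ be periodic modulo $m$. Then
\[
\sum_{N\mf a\leq R}\big|\bM(\mf a\mid v_i,\ \mc E_{\mf a})-\mc X\varrho(\mf a\mid v_i,\ \mc E_{\mf a})\big|\leq m^2X^{1+o(1)}R^{1/d_i^*}.
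\]
\end{lemma}

\begin{proof}
The condition $\mf a\mid v_i$ defines a lattice $\Lambda\subset\Z^2$ of index at most $N\mf a$. Its shortest nonzero vector has length $\lambda(\mf a)\ll R^{1/2}$. Counting points in each coset of $m\Delta\Lambda$ in $\Lambda$, we see that the summand is $O(m^2X/\lambda(\mf a))$, with a constant depending on $\Delta$ and $\Phi$. This suffices if $d_i=1$.

If $d_i\geq2$, then $v_i$ does not vanish at a nonzero vector. By the divisor bound, each vector of length $O(X)$ is then the shortest vector for at most $X^{o(1)}$ ideals. Hence $\sum_{\mf a}\lambda(\mf a)^{-1}\leq X^{o(1)}R^{1/2}$.
\end{proof}

\begin{lemma}\label{local}
Let $p\nmid\Delta$ and $0\leq\sigma\leq1/8$. For $\operatorname{Re}s\geq-\sigma$ we have, with an absolute implied constant,
\[
L_p(s):=\sum_{\mf a\mid p^\infty}\frac{\varrho(\mf a\mid v_i)}{(N\mf a)^s}=1+\frac{\nu_i(p)}{p^{1+s}}+O(p^{-2+4\sigma}).
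\]
\end{lemma}

\begin{proof}
The sum is the mean of $\sum_{\mf a\mid v_i}(N\mf a)^{-s}$ over $(a,b)\in\Z_p^2$. If $(a,b)$ is primitive, then the divisors of $v_i$ are powers of a single prime $\mf p$ of degree $1$, and $\varrho(\mf p^j\mid v_i)=p^{-j}$. The pairs which are $p^j$ times a primitive pair have measure at most $p^{-2j}$. Multiplication by $p^j$ increases $\sum_{\mf a\mid v_i}(N\mf a)^\sigma$ by a factor of at most $(j+1)^4p^{4j\sigma}$. Summing over $j\geq1$ gives the result.
\end{proof}

\subsection{Divisors of critical size}
For the rest of this section, $\theta$ is an algebraic integer of degree $4$. Put
\[
k=\Q(\theta),\qquad k_\R=k\otimes\R,\qquad \OO=\Z[\theta],\qquad V=\Z+\Z\theta,
\]
and fix a norm $|\cdot|$ on $k_\R$.

\begin{proposition}\label{balance}
There is an absolute constant $\eta\in(0,1/100)$ with the following property. Let $\Psi,\Omega$ be smooth compactly supported functions on $k_\R^\times$, and let $A,A'\in[X^{1/2-\eta},X^{1/2+\eta}]$. Let $m\leq X^\eta$, and let $\chi:\OO^2\to\mathbb C$ be periodic modulo $m$ with $|\chi|\leq1$. Then
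\[
\sum_{\substack{\alpha,\beta\in\OO\\ \alpha\beta\in V}}\chi(\alpha,\beta)\,\Omega\Big(\frac{\alpha\beta}X\Big)\Big(\Psi\Big(\frac\alpha A\Big)-\Psi\Big(\frac\alpha{A'}\Big)\Big)\ll_{\theta,\Psi,\Omega}X^{2-\eta}.
\]
\end{proposition}

The proof occupies the rest of the section. We write $Y\lessapprox Y'$ for $|Y|\ll X^{C\eta}Y'$, where $C$ is absolute and independent of $\eta$. Other implied constants may depend on $\theta,\Psi,\Omega$ and $\eta$. Put $\e(x)=e^{2\pi ix}$ and
\[
\Psi_0(\alpha)=\Psi(\alpha/A)-\Psi(\alpha/A'),\qquad W(\alpha,\beta)=\Omega(\alpha\beta/X)\Psi_0(\alpha).
\]
The measure $\mathrm d\alpha/|N\alpha|$ is invariant under dilation, so
\begin{equation}\label{meanzero}
\int_{k_\R}\Psi_0(\alpha)\frac{\mathrm d\alpha}{|N\alpha|}=0 .
\end{equation}

Let $\ell(x)$ be the coefficient of $\theta^3$ in $x\in k_\R$. The pairing $\ell(xy)$ is unimodular on $\OO$, and we use it for Fourier transforms, giving $\OO$ covolume $1$. An element $x\in\OO$ lies in $V$ if and only if $\ell(x)=\ell(\theta x)=0$. For $h\in\Z^2$ and $x\in k_\R$, define
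\[
R(h)=\sum_{(\ell(\alpha\beta),\,\ell(\theta\alpha\beta))=h}(\chi W)(\alpha,\beta),\qquad
U(x)=\sum_{\alpha,\beta\in\OO}(\chi W)(\alpha,\beta)\,\e(\ell(x\alpha\beta)).
\]
We must bound $R(0)$. Note that $R(h)=0$ unless $|h|\ll X$, and that
\begin{equation}\label{fourier}
U(x_1+x_2\theta)=\sum_hR(h)\,\e(h_1x_1+h_2x_2).
\end{equation}

\begin{lemma}\label{wilton}
Uniformly for $x\in k_\R$, we have $U(x)\lessapprox X^2$. Consequently $\sum_h|R(h)|^2\lessapprox X^4$.
\end{lemma}

\begin{proof}
Write $\chi(\alpha,\beta)=\sum_{\gamma\in m^{-1}\OO/\OO}\tilde\chi(\alpha,\gamma)\e(-\ell(\gamma\beta))$, so that $|\tilde\chi|\leq1$. Apply Poisson summation in $\beta$, and group the terms by the value of $w=\gamma/\alpha$, where $\gamma\in m^{-1}\OO$ is the dual variable. This gives
\[
U(x)=X^4\sum_{w\in k}\widehat\Omega(X(w-x))D(w),\qquad
D(w)=\sum_{\alpha\in\mf d_w}\tilde\chi(\alpha,w\alpha)\frac{\Psi_0(\alpha)}{|N\alpha|},
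\]
where $\mf d_w=\{\alpha\in\OO:mw\alpha\in\OO\}$.

We claim that $D(w)\lessapprox X^{-2}$. Let $H^4$ be the index of the ideal $\mf d_w$ in $\OO$. A nonzero $\alpha\in\mf d_w$ has $|N\alpha|\geq H^4$, and so $|\alpha|\gg H$. By Minkowski's second theorem, all the successive minima of $\mf d_w$ are $\asymp H$.

If $H>X^{1/2-3\eta}$, then $D(w)$ has $\lessapprox1$ nonzero terms, each of size $\lessapprox X^{-2}$. Otherwise $m\mf d_w$ has a basis of vectors of length $O(X^{-\eta}\min(A,A'))$. The coefficient $\tilde\chi(\alpha,w\alpha)$ is constant on the cosets of $m\mf d_w$. Poisson summation on each coset, together with \eqref{meanzero}, then gives $D(w)\ll X^{-10}$. This proves the claim.

Now suppose that $D(w)D(w')\neq0$ with $w\neq w'$. There are nonzero $\alpha\in\mf d_w$ and $\alpha'\in\mf d_{w'}$ of size $O(X^{1/2+\eta})$, and $m\alpha\alpha'(w-w')$ is a nonzero element of $\OO$. Hence $|w-w'|\gg X^{-1-3\eta}$. As $\widehat\Omega$ decays rapidly, the sum of $|\widehat\Omega(X(w-x))|$ over all $w$ with $D(w)\neq0$ is $\lessapprox1$. This proves the first assertion. The second follows from \eqref{fourier} and Parseval's identity.
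\end{proof}

\subsection{Roots of binary cubic forms}
For $y=y_1+y_2\theta$, the quantity $N(y)/y$ is a cubic form in $y_1,y_2$. Up to sign, its coefficients are monic integer polynomials in $\theta$ of degrees $0,1,2,3$, so they form a basis of $\OO$. Therefore
\[
x\longmapsto C_x(y_1,y_2)=\ell\big(xN(y)/y\big)
\]
is an isomorphism from $\OO$ to the group of integral binary cubic forms. Let $N_p(x)$ be the number of zeros of $C_x$ in $\PP^1(\F_p)$. Define
\[
a_p(x)=\begin{cases}N_p(x)-1&\text{if }x\notin p\OO,\\ 0&\text{if }x\in p\OO,\end{cases}
\]
so that $|a_p|\leq2$. Its Gowers norms are given by
\[
\|a_p\|_{U^s}^{2^s}=p^{-4(s+1)}\sum_{x_0,\dots,x_s\in\OO/p\OO}\ \prod_{\omega\in\{0,1\}^s}a_p(x_0+\omega_1x_1+\dots+\omega_sx_s).
\]
Estimates for such norms of general trace functions in one variable are given in \cite{FKM}. The case we need has a short proof.

\begin{lemma}\label{gowers}
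For fixed $s\geq1$, we have $\|a_p\|_{U^s}^{2^s}\ll_s p^{-1/2}$.
\end{lemma}

\begin{proof}
Consider the affine space of tuples $(C_0,\dots,C_s)$ of binary cubic forms, and put $C^\omega=C_0+\sum_j\omega_jC_j$. The conditions $\operatorname{disc}C^\omega=0$ define irreducible divisors. These are distinct, since $(C^\omega,C^{\omega'})$ is an arbitrary pair of cubics when $\omega\neq\omega'$.

Away from these divisors, ordering the roots of every $C^\omega$ gives an \'etale cover with group $\prod_\omega S_3$. The geometric monodromy group surjects onto each factor. Inertia at $\operatorname{disc}C^\omega=0$ is a transposition in the factor indexed by $\omega$, and is trivial in the others. Its conjugates generate that factor, so the monodromy group is the whole product.

By the Chebotarev density theorem over finite fields, with the Lang--Weil error term, the Frobenius classes at $\F_p$-points are equidistributed in $\prod_\omega S_3$ up to $O_s(p^{-1/2})$. The number of fixed points of a permutation has mean $1$ on $S_3$, so the main term in $\|a_p\|_{U^s}^{2^s}$ vanishes. Points on the divisors contribute $O_s(p^{-1})$.
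\end{proof}

\subsection{Proof of Proposition \ref{balance}}
Put
\[
\sigma=2^{-23},\qquad Q=X^{2/3+\sigma},\qquad P=Q^{1/16}.
\]
A transitive group of degree $4$ has a fixed point free element. Hence there are $\gg P/\log P$ primes in $[P,2P]$ modulo which the minimal polynomial of $\theta$ has no root. Divide them into $16$ sets of nearly equal size. In this proof only, $q=p_1\cdots p_{16}$ denotes a product of one prime from each set, and $\bE_q$ is the average over all such products. Thus $q\asymp Q$ and $\gcd(q,m)=1$.

\smallskip
\noindent\emph{Step 1: passing to rational points.} For $h\in\Z^2$, define
\[
J(h)=\bE_q\,\frac1{q^2}\sideset{}{^*}\sum_{y\bmod q}\e\Big(\frac{h_1y_1+h_2y_2}q\Big)=\bE_q\prod_{p\mid q}\big(\mathbf 1_{p\mid h}-p^{-2}\big),
\]
where the star means that $\gcd(y_1,y_2,q)=1$. Then $J(0)=1+O(P^{-2})$.

Suppose that $h\neq0$, and let $t=\gcd(h_1,h_2)$. The proportion of $q$ divisible by a given integer $u$ is $\lessapprox1/u$, and it is zero unless $u\ll Q$. Expanding the product gives
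\[
J(h)\lessapprox\sum_{u\mid t,\ u\ll Q}\frac1u\Big(\frac uQ\Big)^2\lessapprox\frac{\min(t,Q)}{Q^2}.
\]
It follows that
\[
\sum_{0<|h|\ll X}J(h)^2\lessapprox\sum_{t\geq1}\frac{X^2}{t^2}\cdot\frac{\min(t,Q)^2}{Q^4}\ll\frac{X^2}{Q^3}=X^{-3\sigma}.
\]
Identify $y$ with $y_1+y_2\theta$, and put $U_q=q^{-2}\sum^*_{y\bmod q}U(y/q)$. By \eqref{fourier}, we have $\sum_hJ(h)R(h)=\bE_qU_q$. Lemma \ref{wilton} and the Cauchy--Schwarz inequality now yield
\begin{equation}\label{jutila}
R(0)\lessapprox\max_q|U_q|+X^{2-3\sigma/2}.
\end{equation}

\smallskip
\noindent\emph{Step 2: Poisson summation.} Fix $q$. By our choice of primes, every $y$ in the sum defining $U_q$ is invertible in $\OO/q\OO$. For $\xi,\xi'\in\OO$, summing first over $\alpha$ shows that
\[
\sum_{\alpha,\beta\bmod q}\e\Big(\frac{\ell(y\alpha\beta+\bar m\xi\alpha+\bar m\xi'\beta)}q\Big)=q^4\,\e\Big(\frac{-\bar m^2\ell(\xi\xi'y^{-1})}q\Big),
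\]
where $m\bar m\equiv1\bmod q$. The sum of the right-hand side over $y$ factors over the primes $p\mid q$. Modulo $p$, the nonzero points $y$ of a line contribute $p-1$ if the line is a zero of $C_{\xi\xi'}$, and $-1$ otherwise. Poisson summation in $\alpha$ and $\beta$ modulo $mq$ therefore gives
\begin{equation}\label{dual}
U_q=\frac1{q^5}\sum_{\xi,\xi'\in\OO}\chi_q(\xi,\xi')\,\widehat W\Big(\frac\xi{mq},\frac{\xi'}{mq}\Big)\prod_{p\mid q}\Big(N_p(\xi\xi')-1-\frac1p\Big).
\end{equation}
Here, with $q\bar q\equiv1\bmod m$,
\[
\chi_q(\xi,\xi')=m^{-8}\sum_{\alpha,\beta\bmod m}\chi(\alpha,\beta)\,\e\big(\bar q\,\ell(\xi\alpha+\xi'\beta)/m\big).
\]
This is periodic modulo $m$ and bounded by $1$.

The terms with $\xi=0$ sum to zero. Indeed, the product in \eqref{dual} is then constant, and undoing the Poisson summation in $\xi'$ gives a linear combination of the integrals $\int W(\alpha,\beta)\,\mathrm d\alpha$ with $\beta\in q\OO$. These vanish, because $W$ is supported where $0<|\beta|\ll X^{1/2+\eta}$. Similarly, the terms with $\xi'=0$ sum to zero. Finally $\widehat W(0,0)=0$ by \eqref{meanzero}. We may thus restrict \eqref{dual} to $\xi\xi'\neq0$.

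We have $\widehat W\ll X^4$. Integration by parts allows us to truncate the sum at $|\xi|,|\xi'|\leq M$, with negligible error, where
\[
M=QX^{-1/2+3\eta}\geq P^3 .
\]
Next we replace the product in \eqref{dual} by $\prod_{p\mid q}a_p(\xi\xi')$. Let $u$ be the largest divisor of $q$ with $\xi\xi'\in u\OO$. The two products differ by $O(1/P)$ if $u=1$, and by $O(u)$ in general. By the divisor bound in $\OO$, there are $\lessapprox M^8/u^4$ pairs with $0\neq\xi\xi'\in u\OO$. Since $X^4M^8Q^{-5}\lessapprox Q^3$, we obtain
\begin{equation}\label{dual2}
U_q\lessapprox\frac{Q^3}P+\frac1{Q^5}\sum_{|\xi|\leq M}\Bigg|\sum_{|\xi'|\leq M}\chi_q(\xi,\xi')\widehat W\Big(\frac\xi{mq},\frac{\xi'}{mq}\Big)\prod_{p\mid q}a_p(\xi\xi')\Bigg|.
\end{equation}
Here we may take $|\cdot|$ to be the supremum norm in the basis $1,\theta,\theta^2,\theta^3$.

\smallskip
\noindent\emph{Step 3: differencing.} A proportion $O(1/P)$ of the $\xi$ are not invertible modulo $q$, and these contribute $\lessapprox Q^3/P$. Fix an invertible $\xi$, and write $\xi'=\xi_0+mx$ with $\xi_0$ fixed modulo $m$. On this class $\chi_q$ is constant. A derivative of order $j$ of the factor $\widehat W$ with respect to $x$ is $\lessapprox X^4M^{-j}$ for $j\leq4$. By partial summation, it is enough to bound
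\[
\Sigma=\sum_{x\in I}\prod_{j=1}^{16}b_j(x),\qquad b_j(x)=a_{p_j}\big(\xi(\xi_0+mx)\big),
\]
where $I\subset\OO$ is a box with sides $O(M)$.

Shift $x$ by $p_1h_1+\dots+p_{15}h_{15}$, where each $h_j\in\OO$ has coordinates in $[1,p_{16}]$, and average over the $h_j$. This changes $\Sigma$ by $O(M^3P^2)$. For fixed $x$ and $j\leq15$, the shifted value of $b_j$ does not depend on $h_j$. Fifteen applications of the Cauchy--Schwarz inequality therefore remove $b_1,\dots,b_{15}$.

Each $p_jh_j$ runs over a complete set of residues modulo $p_{16}$, and $m\xi$ is invertible modulo $p_{16}$. So the average over the $h_j$ is $O(\|a_{p_{16}}\|_{U^{15}})$. By Lemma \ref{gowers},
\[
\Sigma\ll M^4P^{-2^{-16}}+M^3P^2\ll M^4P^{-2^{-16}}.
\]
We insert this in \eqref{dual2}. As $P\geq X^{1/24}$ and $2^{-16}/24>5\sigma$, we find that
\[
U_q\lessapprox Q^3P^{-2^{-16}}\leq X^{2-2\sigma}.
\]
By \eqref{jutila}, $R(0)\lessapprox X^{2-\sigma}$. Taking $\eta$ small enough completes the proof. \qed

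\section{Application of the sieve}\label{sec:sieve}

We return to the notation of Section \ref{prelim}. In this section all implied constants are absolute, and $X$ is large in terms of all the other data. Put
\[
\eps=c'/d,\qquad z=X^{\eps^2/10},\qquad \mc V=\prod_{p\in\mc P,\ p\leq z}(1-g(p)).
\]
Here $c'\leq\eta$ is a small absolute constant, which is chosen before $c$.

We use the fundamental lemma \cite[Lemma 6.3]{IK}. Let $h$ be a multiplicative density function of bounded sieve dimension, and let $s\geq1$. The lemma provides upper and lower bound sieve weights $\lambda_m^\pm$ for the primes up to $y$, bounded by $1$ and supported on squarefree $m\leq y^s$, such that
\[
\sum_m\lambda^\pm_mh(m)=\big(1+O(e^{-s})\big)\prod_{p\leq y}(1-h(p)).
\]
Our functions $h$ are supported on primes $p>P_0$ and satisfy $h(p)\leq(5+d\,\mathbf 1_{p\in\mc P})/p$. Since $d\tau\leq1$, the choice of $P_0$ ensures that the dimension hypothesis holds with absolute constants.

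\subsection{Primes within the level of distribution}
Let $\mc S$ be the set of $(a,b)$ for which $F(a,b)$ has no prime factor $p\in\mc P$ with $p\leq z$. Apply the fundamental lemma with $y=z$ and $s=1/\eps$, so that $m\leq X^{\eps/10}$. By Lemma \ref{lod}, the remainder terms, summed over $m$ and over $N\mf a\leq X^{d_i^*-\eps+o(1)}$, are at most
\begin{equation}\label{rem}
X^{3\eps/10}X^{2-\eps/2+o(1)}=X^{2-\eps/5+o(1)}.
\end{equation}
In particular $\bM(\mc S)=(1+O(\eps))\mc X\mc V$. Define a probability measure by
\[
\bP(\mc E)=\bM(\mc E\cap\mc S)/\bM(\mc S),
\]
and write $\bE$ for its expectation. For the prime ideals $\mf p$ of $\Q(\theta_i)$ of degree $1$ with $z<N\mf p\leq X^{d_i^*-\eps}$, the same argument gives
\begin{equation}\label{prob}
\bP(\mf p\mid v_i)=\frac{1+O(\eps)}{N\mf p}+r_{\mf p},\qquad\sum_{\mf p}|r_{\mf p}|\leq X^{-\eps/10}.
\end{equation}

\begin{lemma}\label{medium}
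The probability that some $F_i(a,b)$ has a prime factor $p\in\mc P$ with $p\leq X^{d_i^*-\eps}$ is $O(d\tau\log(1/\eps))$.
\end{lemma}

\begin{proof}
On $\mc S$ such a prime exceeds $z$. By \eqref{prob}, the probability is at most $2d\sum1/p+o(1)$, where the sum is over $p\in\mc P$ with $z<p\leq X^2$. Partial summation gives the result.
\end{proof}

Write the largest prime factor of $F_i(a,b)$ as $X^{t_i}$. The next lemma is Chebyshev's argument.

\begin{lemma}\label{cheb}
We have $\bE\big(t_i\mathbf 1_{t_i>d_i^*-\eps}\big)\leq d_i-d_i^*+O(\eps)$.
\end{lemma}

\begin{proof}
With $\mf p$ ranging over the ideals in \eqref{prob}, we have
\[
t_i\mathbf 1_{t_i>d_i^*-\eps}+\sum_{\mf p\mid v_i}\frac{\log N\mf p}{\log X}\leq\frac{\log|Nv_i|}{\log X}=d_i+o(1).
\]
By \eqref{prob} and the prime ideal theorem, the sum has expectation $d_i^*+O(\eps)$.
\end{proof}

In particular,
\begin{equation}\label{low}
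\bP(t_i>d_i^*-\eps)\ll\eps\qquad\text{if }d_i\leq2 .
\end{equation}

\subsection{Primes of critical size}

\begin{lemma}\label{middle}
There is an absolute constant $C_0$ such that, if $d_i=4$ and $\eps\leq\delta\leq\eta$, then
\[
\bP\big(F_i(a,b)\text{ has a prime factor in }[X^{2-\delta},X^{2+\delta}]\big)\leq C_0\delta .
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\omega\geq0$, supported in $[1/2,4]$, with $\omega\geq1$ on $[1,2]$. Put $y=X^{\eta/10}\geq z$. We sieve the triples $(a,b,\mf a)$ in which $\mf a$ is an ideal coprime to $\Delta$ dividing $v_i$. For $p\leq y$ with $p\nmid\Delta$, let $\mc E_p$ be the condition
\[
p\mid N\mf a,\qquad\text{or}\qquad p\in\mc P,\ p\leq z\text{ and }p\mid F(a,b).
\]
For squarefree $m\leq y$ coprime to $\Delta$, put
\[
\mc A_m(Y)=\sum_{\mf a}\omega(N\mf a/Y)\,\bM(\mf a\mid v_i,\ \mc E_p\text{ for all }p\mid m).
\]

We first show that, for $X^{2-\eta}\leq Y\leq X^{2+\eta}$,
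\begin{equation}\label{shift}
\mc A_m(Y)=\mc A_m(X^{2-\eta})+O(X^{2-\eta+o(1)}).
\end{equation}
Let $k=\Q(\theta_i)$, and let $\mf c$ run over representatives of its ideal classes. By Dirichlet's unit theorem, there is a smooth compactly supported function $\Psi$ on $k_\R^\times$ such that
\[
\sum_u\Psi(ux)=\omega(|Nx|/N\mf c),
\]
where $u$ runs over the units of $k$. Write $\mf a=\alpha\mf c^{-1}$ and $v_i=\alpha\beta$. The contribution of this ideal class to $\mc A_m(Y)$ becomes a sum over $\alpha\in\mf c$ and $\beta\in\mf c^{-1}$ with $\alpha\beta\in\Q+\Q\theta_i$, weighted by $\Psi(\alpha/Y^{1/4})\Phi(a/X,b/X)$.

Multiply $\alpha$ and $\beta$ by a fixed integer so that they lie in $\Z[\theta_i]$. All the remaining conditions are then congruences on $(\alpha,\beta)$ modulo a fixed multiple of $m$, and they do not depend on $Y$. Since $F_i\neq0$ on the support of $\Phi$, we can extend $\Phi$ to a smooth compactly supported function on $k_\R^\times$. Proposition \ref{balance} now gives \eqref{shift}.

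At $Y'=X^{2-\eta}$ we are within the range of Lemma \ref{lod}. Hence
\[
\mc A_m(Y')=\mc X\sum_{\mf a}\omega(N\mf a/Y')\varrho(\mf a\mid v_i,\ \mc E_p\text{ for all }p\mid m)+O(m^2X^{2-\eta/2+o(1)}).
\]
Let $g^*(p)=g(p)$ if $p\in\mc P$ and $p\leq z$, and let $g^*(p)=0$ otherwise. The Dirichlet series attached to the sum over $\mf a$ is
\[
\prod_{p\nmid m\Delta}L_p(s)\prod_{p\mid m}\big(L_p(s)-1+g^*(p)\big).
\]
By Lemma \ref{local}, this is $\zeta_k(1+s)$ times a function which is holomorphic and at most $X^{o(1)}$ in absolute value on $\operatorname{Re}s\geq-1/8$. Let $\kappa>0$ be the residue at $s=0$ when $m=1$, and put $\tilde\omega=\int\omega(t)\,\mathrm dt/t$. We apply Mellin inversion, move the contour to $\operatorname{Re}s=-1/8$, and use \eqref{shift}. The result is
\[
\mc A_m(Y)=\mc X\tilde\omega\kappa\,h(m)+O(m^2X^{2-\eta/2+o(1)}),\qquad 1-h(p)=\frac{1-g^*(p)}{L_p(0)},
\]
with $h$ multiplicative. The errors sum to at most $X^{2-\eta/5+o(1)}$ over $m\leq y$.

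Mertens' theorem for $k$ gives
\[
\prod_{p\leq y,\ p\nmid\Delta}L_p(0)\sim e^\gamma\kappa\log y,
\]
where $\gamma$ is Euler's constant. By the upper bound sieve with $s=1$, the triples satisfying none of the conditions $\mc E_p$ therefore have total weight
\[
\ll\mc X\kappa\prod_{p\leq y,\ p\nmid\Delta}(1-h(p))\ll\frac{\mc X\mc V}{\log y}\ll\frac{\bM(\mc S)}{\log X}.
\]
The residue $\kappa$ has cancelled, which is why the implied constant is absolute.

Finally, let $(a,b)\in\mc S$, and let $p\in[Y,2Y]$ divide $F_i(a,b)$. This prime is too large to divide both $a$ and $b$, so some ideal $\mf p$ of norm $p$ divides $v_i$. The triple $(a,b,\mf p)$ survives the sieve. Summing over $O(\delta\log X)$ dyadic values of $Y$ proves the lemma.
\end{proof}

\subsection{Proof of Theorems \ref{sieve1} and \ref{friable}}
Put $\delta=\min(\eta,1/(2C_0))$. This is an absolute constant, and we take $c'$ small compared with it. Let $\pi_i=\bP(t_i>d_i^*-\eps)$.

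If $d_i=3$, then Lemma \ref{cheb} gives $\pi_i\leq1/2+O(\eps)$. If $d_i=4$, then Lemma \ref{middle} gives $\bP(t_i>2+\delta)\geq\pi_i-1/2$. Lemma \ref{cheb} then shows that
\[
(2-\eps)\pi_i+\delta\big(\pi_i-\tfrac12\big)\leq2+O(\eps),
\]
and hence
\begin{equation}\label{gain}
\pi_i\leq\frac{2+\delta/2}{2+\delta}+O(\eps)\leq1-\frac\delta6 .
\end{equation}
Theorem \ref{friable} follows from \eqref{gain} on taking $d=4$, $\mc P=\emptyset$ and $\mc B=(0,1)^2$.

In Theorem \ref{sieve1}, at most one factor has $d_i>2$. By \eqref{low}, \eqref{gain} and Lemma \ref{medium}, the probability that $F(a,b)$ has no prime factor in $\mc P$ is at least
\[
\frac\delta6-O(d\eps)-O\big(d\tau\log(1/\eps)\big).
\]
Here $d\eps=c'$ and $d\tau\log(1/\eps)=c\log(d/c')/\log d$. The lower bound is positive if we choose first $c'$ and then $c$ small enough. \qed

\subsection{Proof of Theorem \ref{sieve2}}
With several cubic or quartic factors, we cannot arrange that all prime factors are small. Instead we follow Irving \cite{Irving} and Shute \cite{Shute}, and read off the residue class of a large prime factor from its cofactor.

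\begin{lemma}\label{large}
Assume the hypothesis of Theorem \ref{sieve2}, and let $d_i\in\{3,4\}$. The probability that $F_i(a,b)$ has a prime factor $p_0\in\mc P$ with $p_0>X^{d_i-2+\eps}$ is $O(\tau/\eps^2)$.
\end{lemma}

\begin{proof}
Suppose that $(a,b)\in\mc S$ has such a factor. Then $p_0\nmid\gcd(a,b)$, so the part of $(v_i)$ coprime to $\Delta$ is $\mf p\mf a$, where $N\mf p=p_0$ and $N\mf a\leq X^{2-\eps+o(1)}$. The norm $N\mf a$ has no prime factor in $\mc P$ up to $z$. Moreover $|F_i(a,b)|/n_i=p_0N\mf a$ lies in a fixed reduced class modulo $q$. So $N\mf a$ lies in a fixed set $\mc R$ of at most $\tau\varphi(q)$ reduced classes.

Fix $\mf a$. We sieve $F(a,b)$ by the primes $p\leq z$ in $\mc P$, and $F_i(a,b)$ by the other primes $p\leq z$ not dividing $\Delta N\mf a$. The remainder terms are covered by \eqref{rem}. Hence the probability in question is
\begin{equation}\label{cof}
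\ll\Pi\sum_{N\mf a\bmod q\,\in\,\mc R}w(\mf a)+o(1),
\end{equation}
where
\[
\Pi=\prod_{\substack{p\leq z\\ p\notin\mc P,\ p\nmid\Delta}}(1-g_i(p)),\qquad
w(\mf a)=\varrho(\mf a\mid v_i)\prod_{p\mid N\mf a}(1-g_i(p))^{-1}.
\]
Let $\mc Q$ be the set of primes $p\leq X^2$ which do not divide $\Delta$ and do not lie in $\mc P\cap[1,z]$. By positivity, we may extend the sum in \eqref{cof} to all ideals whose norm is composed of primes in $\mc Q$. For a Dirichlet character $\psi$ modulo $q$, Lemma \ref{local} gives
\[
\Sigma_\psi:=\sum_{\mf a}w(\mf a)\psi(N\mf a)=\prod_{p\in\mc Q}\Big(1+\frac{\nu_i(p)\psi(p)}p+O(p^{-2})\Big).
\]
We have $|\Sigma_\psi|\leq\Sigma_1$. By the prime ideal theorem,
\[
\Pi\,\Sigma_1\ll\prod_{z<p\leq X^2}\Big(1+\frac{\nu_i(p)}p\Big)\ll\eps^{-2}.
\]

Call $\psi$ exceptional if $\sum_{p\notin\mc P}\nu_i(p)(1-\operatorname{Re}\psi(p))/p$ converges. For every other character, $\Sigma_\psi=o(\Sigma_1)$. The primes $p\notin\mc P$ with $\nu_i(p)\geq1$ have lower density at least $1/4-\tau>1/5$. Apart from a set whose reciprocals have a finite sum, they lie in the kernel of every exceptional character. The intersection of these kernels thus has index at most $4$, and so there are at most $4$ exceptional characters.

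By orthogonality, the sum in \eqref{cof} is at most $(4+o(1))\tau\Sigma_1$. The lemma follows.
\end{proof}

We can now account for every prime of $\mc P$ that might divide some $F_i(a,b)$. Those up to $X^{d_i^*-\eps}$ are covered by Lemma \ref{medium}. The larger ones are covered by \eqref{low} if $d_i\leq2$, and by Lemma \ref{large} if $d_i=3$. If $d_i=4$, we use Lemma \ref{large} together with Lemma \ref{middle}, taking $\delta=\eps$. So the probability that $F(a,b)$ has a prime factor in $\mc P$ is
\[
\ll d\eps+d\tau\eps^{-2}=c'+c/c'^2 .
\]
This probability is less than $1$ for suitable $c'$ and $c$, which proves Theorem \ref{sieve2}. \qed

\section{Application to the Hasse principle}

The reduction to a sieve problem is that of Irving \cite[Section 2]{Irving} and Shute \cite[Proposition 5.1]{Shute}. We include the argument.

\begin{proof}[Proof of Theorems \ref{HP1} and \ref{HP2}]
Assume that \eqref{main} is soluble everywhere locally. Let $F(x,y)$ be the product of $y$ and the homogenisations of the distinct primitive irreducible factors of $f$. It has degree at most $d+1$. Let $S$ be any finite set of primes containing those up to $d+1$, those ramified in $K$, and those dividing the content of $f$.

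Let $\mc P$ be the set of primes $p\notin S$ whose Frobenius class lies in $\mc C$. By the Chebotarev density theorem, $\mc P$ has density $T(G)$. By the Kronecker--Weber theorem, it lies in $T^{\ab}(G)\varphi(q)$ reduced classes modulo some $q$ composed of ramified primes.

For $v\in S\cup\{\infty\}$, choose $t_v\in\Q_v$ such that $f(t_v)$ is a nonzero local norm. This is an open condition on $t_v$. For $p\in S$, write $t_p=a_p/b_p$ with $a_p,b_p\in\Z_p$ and $b_p\neq0$. By the Chinese remainder theorem, there is a class modulo an integer $\Delta$, composed of primes in $S$, on which $a/b$ is as close as we wish to each $t_p$. Choose $\mc B$ so that $a/b$ is close to $t_\infty$.

Theorem \ref{sieve1} or Theorem \ref{sieve2} applies with $d+1$ in place of $d$, after decreasing the constant $c$ in the introduction. It gives a pair $(a,b)$ satisfying these conditions for which no prime of $\mc P$ divides $F(a,b)$.

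Put $t=a/b$. Then $f(t)$ is a nonzero local norm at the places in $S\cup\{\infty\}$. For $p\notin S$, the local norms are the elements whose valuation is divisible by the greatest common divisor of the residue degrees above $p$. This divisor is $1$ if $p\notin\mc P$, while $f(t)$ is a $p$-adic unit if $p\in\mc P$. So $f(t)$ is a norm everywhere locally, and the Hasse norm principle shows that it is a global norm.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Sn}]
By \cite[Lemma 5.10]{Shute}, we have $T(S_n)\leq n^{-1/2+o(1)}$. Clearly $T(A_n)\leq2T(S_n)$. So Theorem \ref{HP1} applies with $d=4$ once $n$ is large, and gives the Hasse principle.

The proof above produces a rational $t$ arbitrarily close to finitely many prescribed $t_v$, for which the fibre $\bN(\bx)=f(t)$ has a rational point. This fibre is isomorphic to the norm one torus of $K$, which satisfies weak approximation by \cite{KV,Macedo}. By the implicit function theorem, the fibre has local points close to the given local solutions of \eqref{main}. Weak approximation follows.
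\end{proof}

\section{Application to the Harpaz--Wittenberg conjecture}

Over the ground field $\Q$, \cite[Conjecture 9.1]{HW} reads as follows.

\begin{conjecture}[Harpaz, Wittenberg]\label{conj}
Let $P_1,\dots,P_r\in\Q[t]$ be distinct, monic and irreducible, and write $a_i$ for the image of $t$ in $k_i=\Q[t]/(P_i)$. Take finite extensions $L_i/k_i$ and elements $b_i\in k_i^\times$. Let $S$ be a finite set of places of $\Q$ containing $\infty$, outside which each $b_i$ is a unit and each $L_i/k_i$ is unramified. For $v\in S$, let $t_v\in\Q_v$ be such that $b_i(t_v-a_i)$ is a norm from $(L_i\otimes\Q_v)^\times$ for all $i$.

Then there is $t_0\in\Q$, as close as desired to every $t_v$, with the following property. If $\mf p$ is a prime of $k_i$ not above $S$ and $\operatorname{ord}_{\mf p}(t_0-a_i)>0$, then $L_i$ has a place of degree $1$ over $\mf p$.
\end{conjecture}

As in \cite{Shute}, the hypothesis involving the $b_i$ will not be needed.

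\begin{proof}[Proof of Theorem \ref{HWthm}]
We are free to enlarge $S$. Indeed, at a new prime $p$ we take $t_p$ of very negative valuation, so that $\operatorname{ord}_{\mf p}(t_0-a_i)<0$ for all $\mf p\mid p$. We may therefore assume that $S$ contains the primes up to $d$, and that each $a_i$ generates the ring of $S$-integers of $k_i$ over $\Z_S$. In case (2), we also include the primes dividing $q$ and the finitely many exceptions to the hypothesis.

Let $F$ be the primitive integral homogenisation of $P_1\cdots P_r$. Let $\mc P$ be the set of $p\notin S$ for which some $k_i$ has a prime of norm $p$ with no place of $L_i$ of degree $1$ above it. By the Chebotarev density theorem over the fields $k_i$, the upper density of $\mc P$ is at most $\sum_iT_i$. In case (2), $\mc P$ lies in the given classes modulo $q$.

As in the previous section, Theorem \ref{sieve1} or Theorem \ref{sieve2} gives $t_0=a/b$, close to every $t_v$, such that $F(a,b)$ has no prime factor in $\mc P$. Suppose that $\mf p$ lies above $p\notin S$ and that $\operatorname{ord}_{\mf p}(t_0-a_i)>0$. Then $a_i$ is congruent to a rational number modulo $\mf p$, so $N\mf p=p$. Also $\mf p\mid a-a_ib$, so $p\mid F(a,b)$. Hence $p\notin\mc P$, and $L_i$ has a place of degree $1$ over $\mf p$.
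\end{proof}

\begin{proof}[Proof of Theorem \ref{fib}]
We use \cite[Theorem 9.17]{HW} with $B=0$, as is done for \cite[Theorem 1.6]{Shute}. When the smooth fibres satisfy the Hasse principle and weak approximation, that theorem gives the density of $Z(\Q)$ in the Brauer--Manin set, provided that Conjecture \ref{conj} holds for the points with non-split fibres and for extensions splitting these fibres. Theorem \ref{HWthm} supplies this hypothesis.
\end{proof}

\end{document}
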